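\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\HF}{{\scriptstyle\mathbf H}\mathfrak F}
\newcommand{\GG}{\mathfrak G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\tC}{\widetilde C}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\Rst}{Rst}

\begin{document}

\title[Branch groups and acyclic complexes]{Branch groups and actions on\\ finite dimensional acyclic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no finitely generated branch group lies in Kropholler's class $\HF$, and that neither does any finitely generated infinite group containing its own direct square. We show that every action of the first Grigorchuk group on a finite dimensional contractible complex has a finite orbit. Finally, we exhibit infinite, finitely generated, residually finite, amenable groups for which every such action has a global fixed point.
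\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group and let $X$ be a finite dimensional contractible $G$-CW-complex. This paper is concerned with how large the cell stabilisers of $X$ are forced to be. Kropholler's class $\HF$ \cite{Kr} is the smallest class that includes the finite groups and includes $G$ as soon as it includes all the cell stabilisers of some such $X$.

Few methods are available for proving that a group is outside $\HF$. Kropholler's theorem on groups of type $\mathrm{FP}_\infty$ excludes Thompson's group $\mathbf F$. Small cancellation theory gives infinite finitely generated groups that fix a point in every $X$ as above. The first of these are due to Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\c{a}tkowski \cite{ABJLMS}, and torsion-free ones were found by Fournier-Facio and Sun \cite{FFS} and by Petrosyan \cite{Pe2}.

A third method is due to Gandini \cite{Ga}, who posed the problem of deciding which branch groups lie in $\HF$. He calls an infinite group \emph{multilateral} if it is commensurable with a proper direct power of itself. He shows that finitely generated multilateral groups and finitely generated branch groups have infinite rational cohomological dimension, and his main theorem is that the first Grigorchuk group $\GG$ is outside $\HF$. The proof combines Petrosyan's work on jump cohomology \cite{Pe1} with the theorem of Grigorchuk and Wilson \cite{GW} that all infinite finitely generated subgroups of $\GG$ are commensurable with $\GG$. It carries over to groups whose subgroups are similarly restricted, such as the Gupta--Sidki $3$-group \cite{Gar}. It cannot apply to a group with free abelian subgroups of every finite rank, and so, as Gandini points out, it does not reach virtually torsion-free branch groups.

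We solve Gandini's problem for finitely generated groups: \emph{no finitely generated branch group lies in $\HF$} (Theorem \ref{branch}). The same holds for every finitely generated multilateral group and for the Basilica group. No classification of subgroups is involved. Instead we show that if $2n+1$ commuting finitely generated groups act on an acyclic complex of dimension $n$, then one of them has a subgroup of finite index whose derived subgroup fixes a point (Theorem \ref{product}).

For $\GG$ we prove more: \emph{every finite dimensional contractible $\GG$-CW-complex has a finite orbit} (Theorem \ref{grig}). Thus some stabiliser is always of finite index. We do not know whether $\GG$ must fix a point, but we prove this for certain spinal groups of Bartholdi and \v{S}uni\'c \cite{BS}. It follows that \emph{there are finitely generated residually finite groups of intermediate growth that fix a point in every finite dimensional contractible complex on which they act} (Theorem \ref{example}). The groups of \cite{ABJLMS} with this fixed point property have no non-trivial finite quotients, and we know of no earlier infinite example that is residually finite or amenable. For isometric actions on complete finite dimensional CAT(0) spaces, fixed points are known to exist for all finitely generated periodic amenable groups \cite{HIJKW}. Our complexes are subject to no curvature condition.

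Several ingredients come from earlier work. Testing a cellular chain complex against a cohomology functor that commutes with direct sums is Kropholler's idea \cite{Kr}. The commutator calculation in Proposition \ref{comm} is standard for subdirect products \cite{BHMS}. The closest relative of that proposition is a theorem of Matte Bon, Nekrashevych and Zheng on Schreier graphs of direct products with more than one end \cite[Theorem 3.1]{MNZ}, which corresponds to cohomological degree one. The kernels in Lemma \ref{derived} are of the kind introduced by Stallings \cite{St}. Section \ref{orbits} adapts Browder's exponent argument \cite{Brd}, the localisation theorem in equivariant cohomology \cite{Qu}, and Smith theory \cite{Bre}.

\section{Background}

Throughout, $R$ is a non-zero commutative ring, $p$ is a prime and groups act on the left. A \emph{$p$-group} is a possibly infinite group all of whose elements have $p$-power order. We write $H'$ for the derived subgroup of $H$, and $M\uparrow_H^G$ for $RG\otimes_{RH}M$.

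In a $G$-CW-complex $X$ the stabiliser of a cell fixes it pointwise. Hence the cellular chain complex $C(X)$ with coefficients in $R$ consists of permutation modules. We call $X$ \emph{$R$-acyclic} if the augmented complex $\tC(X)$ is exact; in particular $X$ is then non-empty. An $\Fp$-acyclic complex is $\Z/p^r$-acyclic for all $r\ge1$, by induction on $r$.

Chain complexes are regarded as cochain complexes, with $C_j$ in degree $-j$. For a cochain complex $A$, the subcomplex $\tau_{\le k}A$ agrees with $A$ below degree $k$, consists of the cocycles in degree $k$, and is zero in higher degrees.

Let $F$ be a group and $C$ a bounded complex of $RF$-modules. We denote by $\cA(C)$ the total complex of the double complex of inhomogeneous cochains $C^q(F;C_j)$, which has this term in degree $q-j$; see \cite[VII.5]{Bro}. The functor $\cA$ is exact and takes exact complexes to exact complexes. Since $C^0(F;C_j)=C_j$, inclusion and projection give natural chain maps
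\begin{equation}\label{unit}
C^F\longrightarrow\cA(C)\longrightarrow C
\end{equation}
whose composite is the inclusion of the invariants. If a group $P$ acts on $F$ and $C$ is a complex of $R[F\rtimes P]$-modules, these are maps of complexes of $RP$-modules. Below, $F$ is always a finite direct product of finitely generated free groups. Such a group has a finite classifying space, so $H^q(F;-)$ commutes with direct sums.

For a finite group $P$ we use the cohomology $H^*(P;C)$ and the Tate cohomology $\widehat H^*(P;C)$ of bounded complexes. Both are invariant under quasi-isomorphism, have long exact sequences, commute with direct sums of modules and satisfy Shapiro's lemma. Tate cohomology is annihilated by $|P|$.

Let $T$ be a locally finite spherically homogeneous rooted tree in which every vertex has at least two children, and let $G\le\operatorname{Aut}T$. The \emph{rigid stabiliser} $\Rst(v)$ consists of the elements of $G$ that act trivially outside the subtree below $v$. The group $G$ is a \emph{branch group} if, for every level $V$, it is transitive on $V$ and the direct product $\prod_{v\in V}\Rst(v)$ has finite index in $G$. The groups $\Rst(v)$ are then infinite. If $G$ is finitely generated then so are they, being direct factors of subgroups of finite index.

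If $T$ is the tree of words over a finite alphabet, the \emph{section} of $g$ at $v$ is defined by $g(vw)=g(v)\,g|_v(w)$. An element fixing the first level is written as the tuple of its sections on that level. We write $v*k$ for the automorphism that has section $k$ at $v$ and is trivial outside the subtree below $v$. A level-transitive group $G$ is \emph{regular branch over $K$} if it contains all sections of its elements, $K$ is normal of finite index in $G$, and $v*k\in K$ for all vertices $v$ and all $k\in K$. A general reference is \cite{BGS}.

\section{Direct products and cell stabilisers}

Let $F=F_1\times\dots\times F_m$ be a direct product of finitely generated free groups, with projections $\pi_i\colon F\to F_i$. We call an index $i$ \emph{deficient} for a subgroup $L\le F$ if $\pi_i\bigl(L\cap(F_1\times\dots\times F_i)\bigr)$ has infinite index in $F_i$.

\begin{lem}\label{deficient}
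If $H^q(F;M\uparrow_L^F)\ne0$ for some $RL$-module $M$, then at most $q$ indices are deficient for $L$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Let $\bar F=F/F_1=F_2\times\dots\times F_m$ and let $\bar L$ be the image of $L$ in $\bar F$. By the Lyndon--Hochschild--Serre spectral sequence there is a $t$ with $0\le t\le q$ and
\[
H^{q-t}\bigl(\bar F;H^t(F_1;M\uparrow_L^F)\bigr)\ne0 .
\]
As an $RF_1$-module, $M\uparrow_L^F$ is the direct sum of the translates of $M\uparrow_L^{LF_1}$, indexed by $F/LF_1=\bar F/\bar L$. Since $H^t(F_1;-)$ commutes with direct sums, $H^t(F_1;M\uparrow_L^F)$ is a direct sum indexed by $\bar F/\bar L$, and $\bar F$ permutes the summands as it permutes the indices. This module is therefore induced from $\bar L$ \cite[III.5.3]{Bro}. By induction, at most $q-t$ of the indices $2,\dots,m$ are deficient for $\bar L$.

For $i\ge2$ the group $L\cap(F_1\times\dots\times F_i)$ maps onto $\bar L\cap(F_2\times\dots\times F_i)$, so $i$ is deficient for $L$ exactly when it is deficient for $\bar L$. This completes the proof if $t\ge1$.

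If $t=0$, then $M\uparrow_L^F$ has a non-zero $F_1$-invariant element. Its support is a finite non-empty $F_1$-invariant subset of $F/L$. As $F_1$ is normal, it follows that $L\cap F_1$ has finite index in $F_1$. So the index $1$ is not deficient, and again at most $q$ indices are.
\end{proof}

\begin{prop}\label{comm}
Suppose that $H^q(F;R[F/L])\ne0$. Then for all but at most $2q$ indices $i$ there is a subgroup $H_i$ of finite index in $F_i$ such that $H_i'\le L$.
\end{prop}

\begin{proof}
Put $L_i^-=L\cap(F_1\times\dots\times F_i)$ and $L_i^+=L\cap(F_i\times\dots\times F_m)$. We apply Lemma \ref{deficient} to the given order of the factors and to the reverse order. It shows that $H_i=\pi_i(L_i^-)\cap\pi_i(L_i^+)$ has finite index in $F_i$ for all but at most $2q$ indices. Given $x,y\in H_i$, lift them to $\tilde x\in L_i^-$ and $\tilde y\in L_i^+$. In each coordinate other than the $i$th, one of the two lifts is trivial. Hence $[x,y]=[\tilde x,\tilde y]\in L$.
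\end{proof}

\begin{thm}\label{product}
Let $X$ be an $R$-acyclic $G$-CW-complex of dimension $n$, and let $G_1,\dots,G_m$ be finitely generated subgroups of $G$ that commute with one another. Then there is a cell of $X$ whose stabiliser, for all but at most $2n$ indices $i$, contains the derived subgroup of a subgroup of finite index in $G_i$.
\end{thm}

\begin{proof}
Choose finitely generated free groups $F_i$ mapping onto the $G_i$, and let their product $F$ act on $X$ through $G$. If $H^j(F;C_j(X))$ vanished for all $0\le j\le n$, then dimension shifting along the exact sequence
\[
0\to C_n(X)\to\dots\to C_0(X)\to R\to0
\]
would give $R=H^0(F;R)=0$. So one of these groups is non-zero. Since $H^j(F;-)$ commutes with direct sums, there is a cell of dimension $j\le n$ whose stabiliser $L$ in $F$ satisfies $H^j(F;R[F/L])\ne0$. Now apply Proposition \ref{comm} and take images in $G$.
\end{proof}

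\section{Branch groups, direct squares and $\HF$}

Theorem \ref{product} does not place a finitely generated factor inside a stabiliser, so it cannot be iterated as it stands. We need a property that survives the passage to derived subgroups.

\begin{definition}
A \emph{binary system} in a group $G$ is a family of non-trivial finitely generated subgroups $G_w$, indexed by the finite words $w$ over $\{0,1\}$, such that $G_{w0}$ and $G_{w1}$ lie in $G_w$, commute with each other and intersect trivially.
\end{definition}

The subgroups indexed by the words of a given length generate their direct product. In particular every $G_w$ is infinite.

\begin{lem}\label{derived}
If $G$ contains a binary system, then so do $G'$ and every subgroup of finite index in $G$.
\end{lem}

\begin{proof}
Let $(G_w)$ be a binary system in $G$. If $H$ has finite index in $G$, then $(H\cap G_w)$ is a binary system in $H$.

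Next we show that the kernel of any homomorphism $\phi\colon G\to\Z$ contains a binary system. If $\phi$ vanishes on some $G_u$, we take $(G_{uw})_w$. Otherwise we put
\[
L_w=\ker\phi\cap(G_{0w}\times G_{1w}).
\]
The groups $G_{0w0},G_{1w0},G_{0w1},G_{1w1}$ generate their direct product. So $L_{w0}$ and $L_{w1}$ are commuting subgroups of $L_w$ with trivial intersection. It remains to see that $L_w$ is non-trivial and finitely generated.

Write $\phi(G_{0w})\cap\phi(G_{1w})=k\Z$ with $k\ge1$. For $i=0,1$ let $H_i$ be the preimage of $k\Z$ in $G_{iw}$. Then $H_i$ is finitely generated and $L_w\le H_0\times H_1$. Choose $s_i\in H_i$ with $\phi(s_i)=k$ and a finite set $S_i\subseteq H_i\cap\ker\phi$ with $H_i=\langle s_i,S_i\rangle$. The group $H_i\cap\ker\phi$ is generated by the conjugates of $S_i$ by powers of $s_i$. These are also the conjugates of $S_i$ by powers of $s_0s_1^{-1}$. Every element of $L_w$ is a power of $s_0s_1^{-1}$ times an element of $(H_0\cap\ker\phi)\times(H_1\cap\ker\phi)$. Hence $L_w=\langle s_0s_1^{-1},S_0,S_1\rangle$, as required.

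To treat $G'$ we may replace $G$ by $G_\varnothing$, and so assume that $G$ is finitely generated. Then $G$ has a subgroup $H\ge G'$ of finite index with $H/G'\cong\Z^r$ for some $r\ge0$. We reach $G'$ from $H$ by taking the kernel of a homomorphism to $\Z$ a total of $r$ times.
\end{proof}

\begin{thm}\label{criterion}
Let $G$ contain a binary system. Then every finite dimensional $R$-acyclic $G$-CW-complex has a cell whose stabiliser contains a binary system. Consequently $G\notin\HF$.
\end{thm}

\begin{proof}
Let $n$ be the dimension and choose $k$ with $2^k>2n$. We apply Theorem \ref{product} to the groups $G_w$ with $w$ of length $k$. Some cell stabiliser contains $H'$, where $H$ has finite index in one of these groups. Each $G_w$ contains a binary system, and so $H'$ does by Lemma \ref{derived}.

Thus the class of groups with no binary system is closed under the operation that defines $\HF$. It includes the finite groups, and therefore includes $\HF$.
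\end{proof}

\begin{thm}\label{branch}
No finitely generated branch group lies in $\HF$.
\end{thm}

\begin{proof}
Let $v_\varnothing$ be the root, and recursively let $v_{w0}$ and $v_{w1}$ be distinct children of $v_w$. The groups $\Rst(v_w)$ form a binary system, and Theorem \ref{criterion} applies.
\end{proof}

\begin{cor}\label{square}
Let $G$ be a finitely generated infinite group. If some subgroup of finite index in $G\times G$ embeds in $G$, then $G\notin\HF$. In particular no finitely generated multilateral group lies in $\HF$.
\end{cor}

\begin{proof}
Let $\iota$ be the embedding and let $H$ have finite index in $G$. Then $\iota^{-1}(H)$ has finite index in $G\times G$, so it contains $H_0\times H_1$ with both $H_i$ of finite index in $G$. Thus $H$ contains a copy of $H_0\times H_1$. Iterating gives a binary system in $G$.

If $G$ is multilateral, then a subgroup of finite index in $G^k$ embeds in $G$ for some $k\ge2$. Its intersection with $G\times G$ has finite index in $G\times G$.
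\end{proof}

\begin{rem}
Corollary \ref{square} applies to Tyrer Jones's finitely generated group isomorphic to its square \cite{TJ}. It also recovers $\mathbf F\notin\HF$ without any use of higher finiteness properties. The derived subgroup of the Basilica group is infinite and finitely generated and contains its own direct square \cite[Section 4]{Fr}. Hence the Basilica group, which is not a branch group, contains a binary system and lies outside $\HF$.
\end{rem}

\begin{rem}
Finite generation cannot be dropped from Theorem \ref{branch} or Corollary \ref{square}. The finitary automorphisms of the binary tree form a branch group that contains its own square. This group is countable and locally finite, so it acts on a tree with finite stabilisers.

Countable elementary amenable groups lie in $\HF$. So Theorem \ref{branch} also strengthens Juschenko's theorem \cite{Ju} that finitely generated branch groups are not elementary amenable.
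\end{rem}

\section{Finite orbits and global fixed points}\label{orbits}

We now take into account the way finite subgroups permute the rigid stabilisers. For a $G$-CW-complex $X$, let $Y$ be the subcomplex of cells with finite orbit. It is the directed union of the subcomplexes $X^N$, where $N$ runs over the normal subgroups of finite index in $G$.

\begin{prop}\label{factor}
Let $G$ be a finitely generated periodic branch group, and let $X$ be an $R$-acyclic $G$-CW-complex of dimension at most $n$. Let $P$ be a finite subgroup of $G$, let $N$ be a normal subgroup of finite index in $G$, and let $V$ be a level of the tree. Call an $RP$-module \emph{small} if it is a direct sum of modules induced from subgroups of $P$ that have an orbit of length at most $2n$ on $V$.

Then, in the derived category of $RP$-modules, the inclusion $\tC(X^N)\to\tC(Y)$ factors through a bounded complex having a filtration with $(n+1)^2$ factors, each quasi-isomorphic to a small module placed in a single degree.
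\end{prop}

\begin{proof}
For $v\in V$ the group $N\cap\Rst(v)$ is finitely generated. Since $P$ is finite, we can choose finite generating sets $S_v$ of these groups with $gS_vg^{-1}=S_{gv}$ for all $g\in P$. Let $F_v$ be free on $S_v$ and put $F=\prod_{v\in V}F_v$. Then $P$ acts on $F$, and $F\rtimes P$ acts on $X$ through the evident homomorphism to $G$. The group $F$ acts trivially on $X^N$ and on $V$. Let $D=C(X)/C(Y)$.

We claim that $H^q(F;D_j)$ is small for all $q\le n$ and all $j$. This module is the direct sum of the $H^q(F;R[O])$, where $O$ runs over the $F$-orbits of $j$-cells outside $Y$, and $P$ permutes the summands. So it suffices to show that if $H^q(F;R[O])\ne0$, then the stabiliser of $O$ in $P$ has an orbit of length at most $2n$ on $V$.

For a cell $\sigma$, let $U(\sigma)$ be the set of $v\in V$ such that the $\Rst(v)$-orbit of $\sigma$ is infinite. We have $U(g\sigma)=gU(\sigma)$ for $g\in G$. Hence $U(\sigma)$ is the same set $U$ for all $\sigma\in O$, and the stabiliser of $O$ in $P$ preserves $U$. The set $U$ is non-empty, because $\prod_{v\in V}\Rst(v)$ has finite index in $G$ and $\sigma$ is outside $Y$. On the other hand, by Proposition \ref{comm}, for all but at most $2q$ vertices $v$ the cell $\sigma$ is fixed by $H'$ for some $H$ of finite index in $\Rst(v)$. Such an $H$ is finitely generated and periodic, so $H'$ has finite index in $\Rst(v)$ and $v\notin U$. Thus $1\le|U|\le2n$, and the claim follows.

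Let $\cB\subseteq\cA(D)$ be the total complex formed from the complexes $\tau_{\le n}C^*(F;D_j)$ for $0\le j\le n$. It is bounded. We filter it first by $j$, and then filter each quotient by the truncations $\tau_{\le q}$ for $0\le q\le n$. The $(n+1)^2$ factors are quasi-isomorphic to shifts of the small modules $H^q(F;D_j)$.

We have $\tau_{\le0}\cA(D)\subseteq\cB$. Indeed, the terms $C^q(F;D_j)$ of total degree at most $0$ have $q\le j\le n$, so they all lie in $\cB$ except possibly $C^n(F;D_n)$. Since $D_{n+1}=0$, the component of a total cocycle in this last term is a cocycle of $C^*(F;D_n)$.

By \eqref{unit}, the inclusion in the statement is a composite
\[
\tC(X^N)\longrightarrow\cA(\tC(Y))\longrightarrow\tC(Y).
\]
The first map lands in $\tau_{\le1}\cA(\tC(Y))$, because $\tC(X^N)$ vanishes above degree $1$. In the short exact sequence $0\to\tC(Y)\to\tC(X)\to D\to0$ the middle complex is exact. Hence $\cA(\tC(Y))\cong\cA(D)[-1]$ in the derived category of $RP$-modules. This identifies the map $\tau_{\le1}\cA(\tC(Y))\to\cA(\tC(Y))$ with the shift of $\tau_{\le0}\cA(D)\to\cA(D)$. It therefore factors through $\cB[-1]$.
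\end{proof}

\begin{thm}\label{finiteorbit}
Let $G$ be a finitely generated periodic branch group. Suppose that there is an integer $\kappa$ such that $G$ has finite $p$-subgroups of arbitrarily large order, each of which acts on some level with all vertex stabilisers of order at most $\kappa$. Then every finite dimensional $\Fp$-acyclic $G$-CW-complex has a finite orbit.
\end{thm}

\begin{proof}
Let $X$ be such a complex, of dimension $n$, and suppose that $Y$ is empty. Take a non-trivial subgroup $P$ and a level $V$ as in the hypothesis. We apply Proposition \ref{factor} with $R=\Z/|P|$ and $N=G$. Up to a shift, the map being factored is the identity of the trivial module $R$.

A subgroup of $P$ with an orbit of length at most $2n$ on $V$ has order at most $2n\kappa$. By Shapiro's lemma, the integer $\mu=(2n\kappa)!$ annihilates the Tate cohomology of every small module. So $\mu^{(n+1)^2}$ annihilates the Tate cohomology of the filtered complex, and hence it annihilates $\widehat H^0(P;R)=\Z/|P|$. This bounds $|P|$ in terms of $n$ and $\kappa$, a contradiction.
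\end{proof}

Let $G$ be regular branch over $K$. We call a coset of $K$ \emph{good} if it contains an element that fixes only finitely many vertices of the tree.

\begin{lem}\label{semiregular}
Let $G$ be a $p$-group that is regular branch over $K$, and suppose that all cosets of $K$ are good. Then there is an integer $\kappa$ with the following property. For every $i\ge0$ there is an element $g_i\in G$ of order dividing $\kappa p^i$ whose orbits on some level all have length at least $p^i$.
\end{lem}

\begin{proof}
Choose coset representatives that fix only finitely many vertices. Let $\kappa$ be a common multiple of their orders, and choose $r$ such that none of them fixes a vertex of level $r$. Put $g_0=1$.

Suppose that $g_i$ and a suitable level $V$ have been found, and put $\ell=p^i$. In each $g_i$-orbit of length exactly $\ell$ on $V$ choose a vertex $v$. Let $h_v$ be the section of $g_i^\ell$ at $v$, and choose $k_v\in K$ such that $h_vk_v$ is one of our representatives. Define
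\[
g_{i+1}=g_i\prod_v(v*k_v).
\]
The section of $g_{i+1}^\ell$ at $v$ is $h_vk_v$. So $g_{i+1}^{\kappa\ell}$ is trivial on the subtrees below the orbit of $v$. Moreover, the orbits of $g_{i+1}$ lying $r$ levels below this orbit have lengths that are proper multiples of $\ell$. These lengths are powers of $p$, so they are at least $p\ell$.

All other orbits on $V$ already have length at least $p\ell$. On the subtrees below them $g_{i+1}$ agrees with $g_i$, so $g_{i+1}^{\kappa\ell}$ is trivial there too.
\end{proof}

The groups $\langle g_i\rangle$ have order at least $p^i$, and their vertex stabilisers on the given level have order at most $\kappa$. They therefore satisfy the hypothesis of Theorem \ref{finiteorbit}.

We recall some standard facts from \cite{BGS} and \cite[Chapter VIII]{dlH}. The group $\GG$ is generated by the involution $a$ that exchanges the two halves of the binary tree, together with
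\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
It is a $2$-group, regular branch over the normal closure of $(ab)^2$. If an element of word length $l$ fixes the first level, its two sections have length at most $(l+1)/2$. The Gupta--Sidki $3$-group is generated by a cyclic permutation $a$ of the three maximal subtrees of the ternary tree and by $t=(a,a^{-1},t)$. It is a $3$-group, regular branch over its derived subgroup.

\begin{thm}\label{grig}
Every finite dimensional $\mathbb F_2$-acyclic $\GG$-CW-complex has a finite orbit. In particular this holds for every finite dimensional contractible one. The same is true of the Gupta--Sidki $3$-group, with $\mathbb F_3$ in place of $\mathbb F_2$.
\end{thm}

\begin{proof}
By Theorem \ref{finiteorbit} and Lemma \ref{semiregular}, it is enough to show that all cosets of the branching subgroup $K$ are good. In both groups an element that moves the first level fixes only the root, so its coset is good. If $g$ fixes the first level and its sections on that level lie in good cosets, then $gK$ is good. This is because the sections can be multiplied independently by elements of $K$ without leaving $gK$.

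In $\GG$, the elements
\[
(ab)^2=(ca,ac),\qquad d(ab)^2=(ca,bac)
\]
show that $K$ and $dK$ are good. Then $c=(a,d)$ shows that $cK$ is good, and $b=(a,c)$ shows that $bK$ is good. So $gK$ is good whenever $g$ has length at most one. A longer element either moves the first level or has strictly shorter sections. Hence all cosets are good, by induction on length.

In the Gupta--Sidki group, the cosets that fix the first level are $K$, $tK$ and $t^2K$. The elements $u=(t,a,a^{-1})$ and $w=(a^{-1},t,a)$ are conjugates of $t$, so
\[
t^{-1}u=(a^{-1}t,\,a^2,\,t^{-1}a^{-1})\in K,\qquad uw=(ta^{-1},\,at,\,1)\in t^2K .
\]
The first element shows that $K$ is good, and then the second shows that $t^2K$ is good. Its inverse $tK$ is good as well.
\end{proof}

To obtain global fixed points we need a form of Smith's theorem for infinite $p$-groups acting with finite orbits.

\begin{lem}\label{smith}
Let $G$ be a $p$-group and let $Y$ be a finite dimensional $\Fp$-acyclic $G$-CW-complex all of whose orbits are finite. Then $Y^G$ is $\Fp$-acyclic.
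\end{lem}

\begin{proof}
Coefficients are in $\Fp$. Call a pair $M<N$ of normal subgroups of finite index in $G$ \emph{adjacent} if $[N:M]=p$. The finite quotients of $G$ are $p$-groups, so any two nested normal subgroups of finite index are joined by a chain of adjacent pairs. Also $Y$ is the directed union of the $Y^N$. It therefore suffices to prove that $H_*(Y^M,Y^N)=0$ for all adjacent pairs, since this gives $H_*(Y,Y^G)=0$.

Suppose not, and choose an adjacent pair with $H_s(Y^M,Y^N)\ne0$ and $s$ as large as possible. Using chains of adjacent pairs below $M$, we get $H_j(Y,Y^M)=0$ for $j>s$. Since $Y$ is acyclic, $\tH_j(Y^M)=0$ for $j\ge s$.

Let $g$ generate $N/M$, and put $\alpha=1-g$ and $\beta=\alpha^{p-1}$. These act on $C=\tC(Y^M)$. Each term of $C$ is the direct sum of the corresponding term of $\tC(Y^N)$ and a free $\Fp[N/M]$-module. This gives the exact sequences of Smith theory \cite[III.3]{Bre}:
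\begin{gather*}
0\to\beta C\oplus\tC(Y^N)\to C\to\alpha C\to0,\\
0\to\alpha C\oplus\tC(Y^N)\to C\to\beta C\to0,\\
0\to\alpha C\to C/\tC(Y^N)\to\beta C\to0 .
\end{gather*}
For $j\ge s$, the first two show that $H_j(\beta C)$ is a quotient of $H_{j+1}(\alpha C)$ and that $H_j(\alpha C)$ is a quotient of $H_{j+1}(\beta C)$. As $C$ is bounded, downward induction gives $H_s(\alpha C)=H_s(\beta C)=0$. The third sequence now gives $H_s(Y^M,Y^N)=0$, a contradiction.
\end{proof}

\begin{thm}\label{fixed}
Let $G$ be a finitely generated branch $p$-group. Suppose that $G$ has an infinite elementary abelian subgroup in which every non-trivial element fixes only finitely many vertices. Then for every finite dimensional $\Fp$-acyclic $G$-CW-complex $X$ the fixed set $X^G$ is $\Fp$-acyclic, and in particular non-empty.
\end{thm}

\begin{proof}
Put $R=\Fp$ and $n=\dim X$. By Lemma \ref{smith} it suffices to show that $Y$ is acyclic. For this we show that $\tH_*(X^N)\to\tH_*(Y)$ is zero in all degrees, including degree $-1$, for every normal subgroup $N$ of finite index.

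By hypothesis, $N$ contains a non-trivial finite elementary abelian subgroup $E$ of order greater than $2n$ that acts freely on some level $V$. Let $e\in H^*(E;\Fp)$ be the product of the Bocksteins of the non-zero classes in $H^1(E;\Fp)$. This class is not nilpotent, and it restricts to zero on every proper subgroup. Put $h(C)=H^*(E;C)[e^{-1}]$. Then $h(\Fp)\ne0$, while by Shapiro's lemma $h$ vanishes on direct sums of modules induced from proper subgroups.

We apply Proposition \ref{factor} with $P=E$. A subgroup with an orbit of length at most $2n$ on $V$ is proper. So $h$ vanishes on the filtered complex, and $h(\tC(X^N))\to h(\tC(Y))$ is zero. The functor $h$ also vanishes on the bounded complex $C(Y)/C(Y^E)$, so $h(\tC(Y^E))\to h(\tC(Y))$ is an isomorphism. Now $X^N\subseteq Y^E$, and $E$ acts trivially on both. Hence the map
\[
h(\Fp)\otimes\tH_*(X^N)\longrightarrow h(\Fp)\otimes\tH_*(Y^E)
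\]
induced by inclusion is zero. Therefore $\tH_*(X^N)\to\tH_*(Y^E)$ is zero, and so is $\tH_*(X^N)\to\tH_*(Y)$.
\end{proof}

Examples come from the following construction. Let $A$ and $B$ be non-trivial finite groups, let $y\in A\setminus\{1\}$, and let $\omega_1,\omega_2,\dots$ be epimorphisms $B\to A$. Let $A$ act on the tree of words over the alphabet $A$ by left multiplication on the first letter. For $b\in B$ and $i\ge1$, let $b_i$ be the automorphism that fixes the first level, with section $b_{i+1}$ at the letter $1$, section $\omega_i(b)$ at the letter $y$, and trivial section at the other letters. Put $B_i=\{b_i:b\in B\}$ and $\Gamma_i=\langle A,B_i\rangle$. These are the spinal groups with regular root action.

\begin{thm}[Bartholdi--\v{S}uni\'c \cite{BS}]\label{spinal}
Suppose that every non-trivial element of $B$ lies in $\ker\omega_i$ for infinitely many $i$, and outside $\ker\omega_i$ for infinitely many $i$. Then $\Gamma_1$ is an infinite periodic group of intermediate growth.
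\end{thm}

\begin{thm}\label{example}
For every odd prime $p$ there is an infinite, finitely generated, residually finite $p$-group $\Gamma$ of intermediate growth such that $X^\Gamma$ is $\Fp$-acyclic for every finite dimensional $\Fp$-acyclic $\Gamma$-CW-complex $X$. In particular $\Gamma$ is amenable, and every finite dimensional contractible $\Gamma$-CW-complex has a global fixed point.
\end{thm}

\begin{proof}
Let $A$ and $B$ be the free groups of ranks $2$ and $3$ in the variety of groups of exponent $p$ and nilpotency class at most $2$. Then $A$ is non-abelian of order $p^3$, and $B'\cong\Lambda^2(B/B')$. Every generating triple of $B$ is a free basis, and every element of $\Lambda^2(\Fp^3)$ is decomposable. So each non-trivial $b\in B$ equals $x_1$ or $[x_1,x_2]$ for some free basis $x_1,x_2,x_3$. Factoring out $x_1$ gives an epimorphism onto $A$ that kills $b$, and factoring out $x_3$ gives one that does not.

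Let $(\omega_i)$ run periodically through all the epimorphisms $B\to A$, and put $\Gamma=\Gamma_1$. Then Theorem \ref{spinal} applies. The group $\Gamma$ acts on each level through an iterated wreath product of copies of $A$. Being periodic, it is thus a residually finite $p$-group. We verify the remaining hypotheses of Theorem \ref{fixed}.

Conjugating $b_i$ by $u\in A$ moves its sections at the letters $1$ and $y$ to the letters $u$ and $uy$. So at each letter the sections of the first level stabiliser of $\Gamma_i$ form the group $\Gamma_{i+1}$. It follows that $\Gamma$ is level-transitive, and that
\[
M=\{g\in\Gamma_{i+1}: v*g\in\Gamma_i'\}
\]
is a normal subgroup of $\Gamma_{i+1}$. Conjugation by $A$ shows that $M$ does not depend on the letter $v$. We claim that $\Gamma_{i+1}/M$ is abelian.

The letters $1,y,y^2$ are distinct, so for $b,c\in B$ we have
\[
[b_i,\,yc_iy^{-1}]=y*[\omega_i(b),c_{i+1}].
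\]
Hence $A$ and $B_{i+1}$ commute modulo $M$. If $u\in A\setminus\langle y\rangle$, then $B_{i+1}$ and $uB_{i+1}u^{-1}$ have disjoint supports and so commute. They have the same image modulo $M$, which gives $B_{i+1}'\le M$. Finally, let $b\in B'$. Then $b_i\in\Gamma_i'$, and its section $b_{i+1}$ lies in $M$, so its section $\omega_i(b)$ lies in $M$ too. Thus $A'\le M$, and the claim is proved.

By induction, $v*\Gamma_{i+1}'\le\Gamma$ for every vertex $v$ of level $i$. The group $\Gamma_{i+1}$ is generated by two finite subgroups, so $\Gamma_{i+1}'$ has finite index in it. The stabiliser of level $i$ in $\Gamma$ has all its sections on that level in $\Gamma_{i+1}$. Hence the product of the groups $v*\Gamma_{i+1}'$ has finite index in $\Gamma$, and $\Gamma$ is a branch group.

Choose $z\in A'\setminus\{1\}$, and let $z_i\in\Gamma$ be the product of the elements $v*z$ over all vertices $v$ of level $i$. It multiplies the $(i+1)$st letter of a word by $z$ and changes no other letter. The $z_i$ therefore generate an infinite elementary abelian group, in which each non-trivial element moves every sufficiently long word. Theorem \ref{fixed} now gives the result.
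\end{proof}

The subgroups of $\GG$ supplied by Lemma \ref{semiregular} are cyclic, so they cannot be used in the localisation argument of Theorem \ref{fixed}. We leave the following open.

\begin{question}
Does every finite dimensional contractible $\GG$-CW-complex have a global fixed point? Does every action of a finitely generated periodic branch group on a finite dimensional contractible complex have a finite orbit?
\end{question}

\end{document}
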